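\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\B{{\mathcal B}}
\def\Y{{\mathcal Y}}
\def\bF{{\mathbf F}}
\def\bx{{\mathbf x}}
\def\by{{\mathbf y}}
\def\kS{{\mathfrak S}}
\def\rk{\operatorname{rk}}
\def\wt{\operatorname{wt}}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newenvironment{proof}{\noindent{\bf Proof:}}{\hfill$\Box$\vspace{2ex}}

\title{On the squarefree values of polynomials in many variables\\ and of $a^5+b^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that an integer polynomial of degree $d$ takes squarefree values with the conjectured density whenever its leading form has Birch rank at least $d^{\log_2\log_2d+C}$, where $C$ is an absolute constant. The circle method requires a rank exponential in $d$.

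We also prove the conjectured asymptotic for the squarefree values of $\alpha a^5+\beta b^4$, and so determine the density of quintic trinomials $x^5+ax+b$ with squarefree discriminant. Both results are unconditional and save a power in the error term.
\end{abstract}

\section{Introduction}

How often is the value of an integer polynomial squarefree? Suppose that $F\in\Z[x_1,\ldots,x_n]$ has no repeated factor, and let $\rho_F(m)$ be its number of zeros modulo $m$. The expected answer is
$$\kS(F)=\prod_p\big(1-\rho_F(p^2)p^{-2n}\big).$$
In one variable, Hooley \cite{Ho} confirmed this for cubics, and a recent preprint \cite{OAI} does so for irreducible quartics. Greaves \cite{Gr} treated binary forms of degree at most $6$. Bhargava--Shankar--Wang \cite{BSW} treated the discriminant of the general monic polynomial. Sanjaya--Wang \cite{SW} combined that approach with the circle method to handle $a^4+b^3$, and with it the discriminant of $x^4+ax+b$.

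Under the $abc$-conjecture, Granville \cite{Gra} settled the case $n=1$, and Poonen \cite{Po} settled the general case for suitably lopsided boxes. Mukhopadhyay--Murty--Srinivas \cite{MMS} used the same conjecture for the discriminants of $x^k+ax+b$ with $k\geq5$ odd.

For polynomials of large degree and no special shape, unconditional results need many variables. Let $F^*$ be the leading form of a polynomial $F$ of degree $d\geq2$. The \emph{rank} $\rk F$ is the codimension of $\{\nabla F^*=0\}$ in $\C^n$, so that $\rk F=n$ when $F^*$ is nonsingular. Destagnol--Sofos \cite{DS} obtained the conjectured density when $\rk F>\frac13(d-1)2^d$. The factor $2^d$ comes from Weyl differencing, as in Birch's theorem \cite{Bi}. To our knowledge, the refinements of Birch's method over $\Q$, such as \cite{BP,DW}, all remain exponential in $d$. Over function fields, Hase-Liu \cite{HL} has reduced the requirement in Birch's theorem to a quadratic one.

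We make progress both in many variables and in two. Our first result replaces the exponential rank by one that is nearly polynomial.

\begin{theorem}\label{thm:many}
There is an absolute constant $C$ with the following property. If $F\in\Z[x_1,\ldots,x_n]$ has degree $d\geq2$ and
\begin{equation}\label{eq:rank}
\rk F\geq d^{\,\log_2\log_2d+C},
\end{equation}
then there exists $\delta>0$ such that
$$\#\{\bx\in\Z^n\cap[-B,B]^n\colon F(\bx)\mbox{ is squarefree}\}=\kS(F)(2B)^n+O_F(B^{n-\delta}).$$
\end{theorem}

Our second result carries \cite{SW} from quartic to quintic trinomials. There are now $X^9$ pairs $(a,b)$ and the values have size $X^{20}$. So, unlike in \cite{SW}, the primes whose squares must be excluded outnumber the pairs.

\begin{theorem}\label{thm:two}
Let $F=\alpha a^5+\beta b^4$, where $\alpha$ and $\beta$ are nonzero integers. Then
$$\#\{(a,b)\in\Z^2\colon |a|\leq X^4,\ |b|\leq X^5,\ F(a,b)\mbox{ is squarefree}\}=4\kS(F)X^9+O_{F,\epsilon}(X^{8.8+\epsilon}).$$
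\end{theorem}

The discriminant of $x^5+ax+b$ is $\Delta(a,b)=256a^5+3125b^4$. Computing its local densities gives:

\begin{theorem}\label{thm:trinomial}
Order the trinomials $x^5+ax+b$ by $\max\{|a|^{1/4},|b|^{1/5}\}$. Those with squarefree discriminant have density
$$\frac25\prod_{p\neq2,5}\Big(1-\frac2{p^2}+\frac1{p^3}\Big)\approx29.53\%.$$
\end{theorem}

In both problems the difficulty lies with the large primes. We prove the following tail estimates.

\begin{theorem}\label{thm:tail}
{\rm(a)} If $F$ satisfies \eqref{eq:rank}, then there exists $\delta>0$ such that
$$\#\{\bx\in\Z^n\cap[-B,B]^n\colon p^2\mid F(\bx)\mbox{ for some prime }p>B^{1/2}\}=O_F(B^{n-\delta}).$$
{\rm(b)} For every $\epsilon>0$,
$$\#\{(a,b)\in\Z^2\colon |a|\leq X^4,\ |b|\leq X^5,\ p^2\mid\Delta(a,b)\mbox{ for some prime }p>X\}=O_\epsilon(X^{8.8+\epsilon}).$$
\end{theorem}

Part (a) rests on a lower bound for the number of values of a polynomial map. A \emph{system} is a tuple $\bF=(F_1,\ldots,F_R)$ of integer polynomials of the same degree $d\geq2$. Its rank is the least codimension of $\{\nabla\sum\lambda_iF_i^*=0\}$ over all nonzero $\lambda\in\C^R$. A \emph{box} is a product of finite intervals of integers, and its \emph{sides} are the cardinalities of these intervals.

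\begin{theorem}\label{thm:values}
Let $\bF$ be a system of $R$ polynomials of degree $d$. Suppose that either
\begin{itemize}
\item[\rm(a)] $\rk\bF\geq R(d+1)^\ell$ and $\kappa=\frac1{400}d^{1-2^{-\ell}}$, for an integer $\ell\geq0$; or
\item[\rm(b)] $\rk\bF\geq R\,d^{\,\log_2\log_2d+C(\epsilon)}$ and $\kappa=(1-\epsilon)d$, where $\epsilon>0$ and $C(\epsilon)$ is large in terms of $\epsilon$ alone.
\end{itemize}
Then there exists $\delta>0$ such that the following holds for large $B$. If $\B$ is a box with sides at least $B$, and $A\subset\B$ satisfies $|A|\geq B^{-\delta}|\B|$, then $|\bF(A)|\geq B^{\kappa R}$.
\end{theorem}

Since $\bF$ takes $O(B^{dR})$ values on $[1,B]^n$, the exponent in (b) is optimal up to $\epsilon$.

Here is an outline of the proofs. For Theorem \ref{thm:values}, we show that $\bF$ meets nearly as many residue classes modulo $r^k$ as possible, where $r$ is a little smaller than $B$. This is easy for $k=1$. To increase $k$, we split $r$ into coprime factors and introduce them one at a time. Along a progression whose step is the product of the earlier factors, $\bF$ has degree less than $k$ modulo their $k$-th powers. These residues therefore carry too little information to constrain $\bF$ modulo the next factor. One round multiplies the required rank by $d+1$ and replaces $k$ by about $\sqrt{dk}$. After $\log_2\log_2d$ rounds, $k$ is comparable to $d$. Lowering the degree by a congruence goes back to Linnik's $p$-adic method, and restricting polynomials to lines that meet a set often is familiar from Dvir's work \cite{Dv}.

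Theorem \ref{thm:tail}(a) follows by restricting $F$ to lines. We show that few one-variable polynomials have large square factors at many small arguments, whereas by Theorem \ref{thm:values} the restrictions of $F$ are numerous.

For Theorem \ref{thm:tail}(b) we use two arguments, which meet at $p=X^{5.2}$. Below this point, we write the double root of $x^5+ax+b$ modulo $p$ as a fraction $u/v$ of small height, in the spirit of \cite{Gr}. Since three coefficients vanish, we obtain a multiplicative congruence modulo $v^4$, which we treat with Dirichlet characters. Above it, we count polynomials through the fields they generate, an idea also used in \cite{BhW}. The cusp analysis for quintic rings that this needs builds on Bhargava's \cite{Bh2}. Related studies of the successive minima of quintic rings and covers are \cite{BH,CL,Ve}.

The constant $C$ is effective but large, so Theorem \ref{thm:many} improves on \cite{DS} only for large $d$. We do not reach a rank polynomial in $d$, nor trinomials of degree $6$. Note also that the theorem of \cite{OAI} concerns a fixed quartic. It does not give Theorem \ref{thm:two}, where the constant term $\alpha a^5$ is as large as $b^4$.

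Section \ref{sec:values} proves Theorem \ref{thm:values}. Sections \ref{sec:lines} and \ref{sec:quintic} prove the two parts of Theorem \ref{thm:tail}, and Section \ref{sec:quintic} can be read on its own. Section \ref{sec:proof} deduces the remaining theorems.

\section{Counting values by restricting to affine subspaces}\label{sec:values}

In this section a parameter $z$ tends to infinity along a sequence, and we pass to subsequences freely. Boxes, their subsets and moduli may depend on $z$. Polynomials and all other parameters are fixed. We write $S\lesssim T$ for $S\leq z^{o(1)}T$, and call a subset $A$ of a box $\B$ \emph{dense} if $|A|\gtrsim|\B|$.

\subsection{Preliminary lemmas}

For a system $\bF$ and $j\geq1$, expand
$$\bF(\bx+u_1\by_1+\cdots+u_j\by_j)=\sum_{|\nu|\leq d}\bF_\nu(\bx,\by_1,\ldots,\by_j)\,u^\nu,$$
where $\nu$ runs over multi-indices. Let $\bF^{[j]}$ be the system formed by the $R\binom{d+j}j$ components of the $\bF_\nu$.

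\begin{lemma}\label{lem:rank}
We have $\rk\bF^{[j]}\geq\rk\bF$.
\end{lemma}

\begin{proof}
We may assume that the $F_i$ are forms. On the subspace $\Pi$ given by $\by_l=\xi_l\bx$ for all $l$, the vector $\bF_\nu$ equals $\xi^\nu\bF(\bx)$ times a multinomial coefficient. Let $\Psi$ be a nontrivial linear combination of the components of $\bF^{[j]}$. For generic $\xi$, the restriction $\Psi|_\Pi$ is then a nontrivial combination of the $F_i$. The locus $Z=\{\nabla\Psi=0\}$ is a cone, so the codimension of $Z\cap\Pi$ in $\Pi$ is at most the codimension of $Z$. Since $Z\cap\Pi$ lies in the critical locus of $\Psi|_\Pi$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:base}
Suppose that $\rk\bF\geq R$. Let $r$ be a power of a prime $p\geq z$, and let $A$ be dense in a box $\B$ with sides at least $r$. Then $|\bF(A)\bmod r|\gtrsim r^R$.
\end{lemma}

\begin{proof}
The pairs $(\lambda,\bx)\in\mathbb P^{R-1}\times\C^n$ with $\nabla\sum\lambda_iF_i^*(\bx)=0$ form a variety of dimension at most $R-1+n-\rk\bF<n$. Hence some $R\times R$ minor of the Jacobian matrix of the $F_i^*$ is a nonzero polynomial. So is the corresponding minor $J$ for $\bF$, say the one for $x_1,\ldots,x_R$.

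Remove from $A$ the $O(|\B|/p)$ points with $p\mid J(\bx)$. What remains is dense. Given $x_{R+1},\ldots,x_n$ and $\bF(\bx)$ modulo $r$, B\'ezout's theorem and Hensel's lemma leave at most $d^R$ choices for $\bx\bmod r$. Each value of $\bF\bmod r$ is therefore taken $O(|\B|r^{-R})$ times.
\end{proof}

\begin{lemma}\label{lem:chain}
Let $\phi_1,\ldots,\phi_m$ be maps on a finite set $A$, and let $K_1,\ldots,K_m>0$. Suppose that $(\phi_1,\ldots,\phi_m)$ takes at most $K_1\cdots K_m$ values. Then there exist $i$ and $A'\subset A$, with $|A'|\geq2^{-m}|A|$, such that $\phi_i$ takes at most $K_i$ values on each fibre of $(\phi_1,\ldots,\phi_{i-1})$ in $A'$.
\end{lemma}

\begin{proof}
We use induction on $m$, the case $m=1$ being clear. At most $K_1\cdots K_{m-1}$ fibres of $(\phi_1,\ldots,\phi_{m-1})$ carry more than $K_m$ values of $\phi_m$. If their union contains half of $A$, apply the induction hypothesis to it. Otherwise let $A'$ be its complement and take $i=m$.
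\end{proof}

\begin{lemma}\label{lem:interp}
Fix $j,e\geq1$ and $c>0$. Let $D,Y$ be positive integers, and put $\Y=\{1,\ldots,Y\}^n$. Let $A$ be dense in a box $\B\subset\Z^n$ with sides at least $z^cDY$. Then there exist $U\lesssim1$, a set $\Omega\subset\{1,\ldots,U\}^j$ of $\binom{e+j}j$ points on which no nonzero polynomial of degree at most $e$ vanishes, and a dense set $A^*\subset\B\times\Y^j$, such that
$$\bx+D(u_1\by_1+\cdots+u_j\by_j)\in A\qquad\mbox{for all }(\bx,\by_1,\ldots,\by_j)\in A^*\mbox{ and }u\in\Omega.$$
\end{lemma}

\begin{proof}
Put $\tau=|A|/|\B|$ and $U=\lceil8e/\tau\rceil$. Call $u\in\{1,\ldots,U\}^j$ good for the tuple $(\bx,\by_1,\ldots,\by_j)$ if the displayed point lies in $A$. For given $u$ and $\by_1,\ldots,\by_j$, this holds for a proportion at least $\tau-njUz^{-c}\geq\tau/2$ of the $\bx\in\B$. So for a proportion at least $\tau/4$ of the tuples, a proportion at least $\tau/4>e/U$ of the $u$ are good.

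By the Schwartz--Zippel lemma, no nonzero polynomial of degree at most $e$ vanishes at all the good $u$ of such a tuple. These $u$ therefore contain a set $\Omega$ of the required kind. There are $U^{O(1)}\lesssim1$ possible sets $\Omega$, so one of them serves a dense set of tuples.
\end{proof}

\subsection{Raising the modulus}

Fix an integer $L\geq2$. We say that a system $\bF$ of $R$ polynomials is \emph{$(k,\eta)$-full} if there exists $N\geq1$ with the following property. Let $h\geq1$ be any fixed integer, and let $r=(p_1\cdots p_N)^h$ with distinct primes $p_i\in[z,2z]$. Then every dense subset $A$ of a box with sides at least $r^{1+1/L}$ satisfies
$$|\bF(A)\bmod r^k|\gtrsim r^{(1-\eta)Rk}.$$
By Lemma \ref{lem:base}, a system of rank at least $R$ is $(1,0)$-full. The next result is the key step.

\begin{proposition}\label{prop:raise}
Suppose that $\bF^{[j]}$ is $(k,\eta)$-full. Let $g$ be a positive integer with $K=gk\leq d$. Then $\bF$ is $(K,\eta+\theta)$-full, where
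$$\theta=\frac{2Lg}{j+1}\binom{K+j}j\binom{d+j}j^{-1}.$$
\end{proposition}

\begin{proof}
Put $m=2Lg$ and $M=\binom{d+j}j$. Suppose that $N$ primes work for $\bF^{[j]}$. We claim that $mN$ primes work for $\bF$. If not, there is a fixed $\eta'>\eta+\theta$ such that, along a sequence of $r$ and $A\subset\B$ as in the definition,
$$|\bF(A)\bmod r^K|\leq r^{(1-\eta')RK}.$$
Write $r=r_1\cdots r_m$, where the $r_i$ are coprime and each involves $N$ of the primes. Apply Lemma \ref{lem:chain} to the maps $\bF\bmod r_i^K$. We obtain an index $i$ and a dense set $A'\subset\B$ such that, with $D=r_1\cdots r_{i-1}$,
\begin{equation}\label{eq:fibre}
\mbox{on $A'$, each value of $\bF\bmod D^K$ allows at most $r_i^{(1-\eta')RK}$ values of $\bF\bmod r_i^K$.}
\end{equation}

Let $Y=\lceil r_i^{g(1+1/L)}\rceil$. Since $r_i=r^{1/m+o(1)}$, we have $DY\lesssim r^{1+3/(4L)}$. So Lemma \ref{lem:interp} applies to $A'$ with $e=d$, and gives $\Omega$ and $A^*$. To each tuple in $A^*$ we attach the polynomial
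$$\mathbf f(u)=\bF\big(\bx+D(u_1\by_1+\cdots+u_j\by_j)\big)=\sum_{|\nu|\leq d}D^{|\nu|}\bF_\nu u^\nu.$$
Its reduction modulo $D^K$ is determined by the residues $\bF_\nu\bmod D^{K-|\nu|}$ with $|\nu|<K$. This reduction therefore has at most $D^{RE}$ possibilities, where
$$E=\sum_{|\nu|<K}(K-|\nu|)=\binom{K+j}{j+1}=\frac K{j+1}\binom{K+j}j.$$
As $D\lesssim r_i^m$, we have $D^{RE}\lesssim r_i^{\theta RKM}$.

Once $\mathbf f\bmod D^K$ is given, \eqref{eq:fibre} leaves at most $r_i^{(1-\eta')RKM}$ possibilities for the values of $\mathbf f\bmod r_i^K$ on $\Omega$. The interpolation determinant of $\Omega$ is a nonzero integer of size $z^{o(1)}$, so it is prime to $r_i$. So is $D$. These values therefore determine every $\bF_\nu\bmod r_i^K$, and we conclude that
$$|\bF^{[j]}(A^*)\bmod r_i^K|\lesssim r_i^{(1-\eta'+\theta)RKM}.$$

On the other hand, $r_i^K=(r_i^g)^k$, and $A^*$ is dense in a box with sides at least $(r_i^g)^{1+1/L}$. By the hypothesis on $\bF^{[j]}$, the left side is $\gtrsim r_i^{(1-\eta)RKM}$. Hence $\eta'\leq\eta+\theta$, a contradiction.
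\end{proof}

\begin{proposition}\label{prop:iterate}
Let $\ell\geq0$ and $0<\eta\leq1$. There is an integer $k=k(d,L,\ell,\eta)$ with
$$\frac{\eta}{32L}\,d^{1-2^{-\ell}}\leq k\leq\max\{1,\eta d\}$$
such that, for all $R$, every system of $R$ polynomials of degree $d$ and rank at least $R(d+1)^\ell$ is $(k,\eta)$-full.
\end{proposition}

\begin{proof}
For $\ell=0$ take $k=1$. For $\ell\geq1$, let $k'$ be the integer attached to $\ell-1$ and $\eta/2$. If $\rk\bF\geq R(d+1)^\ell$, then both $\bF$ and $\bF^{[1]}$ are $(k',\eta/2)$-full, the latter by Lemma \ref{lem:rank}. Put $g=\lfloor(\eta d/(4Lk'))^{1/2}\rfloor$.

If $g=0$, then $k'>\eta d/(4L)$ and we take $k=k'$. Otherwise take $k=gk'$, so that $k\leq g^2k'\leq\eta d$. Proposition \ref{prop:raise} applies with $j=1$ and
$$\theta=Lg\,\frac{k+1}{d+1}\leq\frac{2Lg^2k'}d\leq\frac\eta2.$$
Thus $\bF$ is $(k,\eta)$-full. Finally,
$$k\geq\frac12\Big(\frac{\eta dk'}{4L}\Big)^{1/2}\geq\frac12\Big(\frac{\eta d}{4L}\cdot\frac\eta{64L}\,d^{1-2^{1-\ell}}\Big)^{1/2}=\frac\eta{32L}\,d^{1-2^{-\ell}},$$
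as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:values}}

It suffices to show that $\bF$ is $(k,\eta)$-full for some $k,\eta,L$ with
\begin{equation}\label{eq:enough}
\frac{(1-\eta)k}{1+1/L}>\kappa.
\end{equation}
Indeed, if no $\delta$ works, there is a sequence $B\to\infty$ of counterexamples with $|A|\geq B^{-o(1)}|\B|$. Define $z$ by $(2z)^{N(1+1/L)}=B$, and let $r$ be a product of $N$ distinct primes in $[z,2z]$. Then $A$ is dense and $|\bF(A)|\gtrsim r^{(1-\eta)Rk}$. By \eqref{eq:enough}, this contradicts $|\bF(A)|<B^{\kappa R}$.

In case (a), apply Proposition \ref{prop:iterate} with $L=2$ and $\eta=1/2$. The left side of \eqref{eq:enough} is then at least $\frac1{384}d^{1-2^{-\ell}}$.

In case (b), let $L$ be large in terms of $\epsilon$, and put $\ell=\lceil\log_2\log_2d\rceil$ and $j=128L^4$. Since $\ell\leq d$, we have
$$\binom{d+j}j(d+1)^\ell\leq(d+1)^{j+\ell}\leq d^{\,\log_2\log_2d+2j+3}.$$
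Take $C(\epsilon)=2j+3$, and note that $d^{2^{-\ell}}\leq2$. By Lemma \ref{lem:rank} and Proposition \ref{prop:iterate}, the system $\bF^{[j]}$ is $(k,1/L)$-full for some $k$ with $d/(64L^2)\leq k\leq\max\{1,d/L\}$. Put $g=\lfloor d/k\rfloor\leq64L^2$. Then $gk\geq(1-1/L)d$, and Proposition \ref{prop:raise} applies with $\theta\leq2Lg/(j+1)\leq1/L$. So $\bF$ is $(gk,2/L)$-full, which gives \eqref{eq:enough} when $L$ is large. \hfill$\Box$

\section{Counting large square factors along lines}\label{sec:lines}

For $f\in\Z[T]$, let $|f|$ be the largest absolute value of a coefficient. There are about $H^{d+1}$ polynomials of degree $d$ with $|f|\leq H$. We first show that few of them have large square factors at many small arguments.

\begin{proposition}\label{prop:few}
Let $d\geq2$ and $c>0$. There exists $s=s(d,c)>d$ such that the following holds for large $H$. Let $P\geq H^c$ and $U<P$, and let $\Omega\subset\{1,\ldots,U\}$ have $s$ elements. Let $\mathcal E$ be the set of $f\in\Z[T]$ of degree $d$ with $|f|\leq H$ such that:
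\begin{itemize}
\item[\rm(i)] $f$ is irreducible over $\Q$, and is nonzero modulo every prime $p\geq P$;
\item[\rm(ii)] for each $u\in\Omega$, there is a prime $p_u\in[P,2P]$ with $p_u^2\mid f(u)$.
\end{itemize}
Then $|\mathcal E|\ll_{d,c}U^{d(d+1)}H^{3(d+1)/4}$.
\end{proposition}

\begin{proof}
Each $f(u)$ is nonzero and $O(U^dH)$, so by (ii) it has $O(U^dH/P)$ possible values. As $d+1$ values determine $f$, this settles the case $P\geq H^{1/4}$. Assume now that $P<H^{1/4}$.

Let $\Lambda_0$ be the lattice of integer polynomials of degree at most $d$. For a sublattice $\Lambda$, let $N(\Lambda)$ be the number of $g\in\Lambda$ with $|g|\leq H$. Given $f\in\mathcal E$, we construct lattices $\Lambda_0\supset\Lambda_1\supset\cdots$ containing $f$.

Suppose that $\Lambda_t$ contains some $g\notin\Q f$ with $|g|\leq H/P^2$. By (i), the resultant of $f$ and $g$ is nonzero. It is $O(H^{2d})$, so it has $O_{d,c}(1)$ prime factors in $[P,2P]$. Also by (i), a given prime equals $p_u$ for at most $d$ values of $u$. If $s$ is large enough, some $p_u$ does not divide the resultant, and then $p_u\nmid g(u)$. For this $u$, put
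$$\Lambda_{t+1}=\{g'\in\Lambda_t\colon p_u^2\mid g'(u)\}.$$
The polynomials $g'+lg$ with $g'\in\Lambda_{t+1}$, $|g'|\leq H$ and $0\leq l<p_u^2$ are distinct. They lie in $\Lambda_t$ and have coefficients at most $5H$. Any cube of side $H$ contains at most $N(\Lambda_t)$ points of $\Lambda_t$, so
$$P^2N(\Lambda_{t+1})\leq10^{d+1}N(\Lambda_t).$$
The construction therefore stops at some $t=O_{d,c}(1)$, with $N(\Lambda_t)\ll H^{d+1}P^{-2t}$. For given $t$, there are $O(P^t)$ possibilities for $\Lambda_t$.

We now count the $f$ for which the construction stops at a given $\Lambda_t$. If $\Lambda_t$ contains some $g\neq0$ with $|g|\leq H/P^2$, then $f\in\Q g$, which leaves $O(H)$ choices. If not, then $N(\Lambda_t)\ll P^{2(d+1)}\leq H^{(d+1)/2}$. In either case the number of $f$ is
$$\ll\min\{H^{(d+1)/2},\,H^{d+1}P^{-2t}\}\leq H^{3(d+1)/4}P^{-t}.$$
Summing over $\Lambda_t$ and $t$ completes the proof.
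\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:tail}(a):}
Take $C=C(1/10)+2$. By Lemma \ref{lem:rank}, Theorem \ref{thm:values}(b) then applies with $\epsilon=1/10$ to the system $F^{[1]}$, which consists of the $d+1$ coefficients of $F(\bx+T\by)$.

Suppose that no $\delta$ works, and use the conventions of Section \ref{sec:values} with $z=B$. The box $\B=\Z^n\cap[-B,B]^n$ contains $O(B^{n-1})$ zeros of $F$. By a dyadic decomposition, there exist $P\geq B^{1/2}$ and a dense set $A\subset\B$ such that each $F(\bx)$ with $\bx\in A$ is divisible by the square of a prime in $[P,2P]$.

Let $s=s(d,1/(3d))$. Apply Lemma \ref{lem:interp} with $j=D=1$, $e=s-1$ and $Y=\lceil B^{1-1/(10n)}\rceil$. For $(\bx,\by)\in A^*$, the polynomial $f(T)=F(\bx+T\by)$ satisfies (ii) and $|f|\leq H$, for some $H\asymp B^d$. We claim that $f$ has degree $d$ and satisfies (i) for all pairs in $\B\times\Y$ outside a proportion $O(B^{-1/3})$.

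The leading coefficient $F^*(\by)$ vanishes for a proportion $O(1/Y)$ of the $\by$. Otherwise it has $O(1)$ prime factors $p\geq B^{1/2}$, and each of them divides $f(0)=F(\bx)$ for a proportion $O(B^{-1/2})$ of the $\bx$. Next, $F$ is irreducible, since a reducible form has rank at most $2$. The substitution $\bx\mapsto\bx+T\by$ is an automorphism of $\Q[\bx,\by,T]$, so $F(\bx+T\by)$ is irreducible as well. By Cohen's quantitative form of Hilbert's irreducibility theorem \cite{Co}, the specialization $f$ is reducible for $O(B^{2n-1/2}\log B)$ pairs in $[-B,B]^{2n}$. Since $|\B\times\Y|\gg B^{2n-1/10}$, the claim follows.

After these pairs are removed, $A^*$ is still dense. Theorem \ref{thm:values}(b) and Proposition \ref{prop:few} now give
$$B^{0.81\,d(d+1)}\leq Y^{0.9\,d(d+1)}\leq|F^{[1]}(A^*)|\lesssim B^{0.75\,d(d+1)},$$
which is impossible. \hfill$\Box$

\section{Counting trinomials using characters and quintic fields}\label{sec:quintic}

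Throughout this section $X$ is large, $|a|\leq X^4$, $|b|\leq X^5$, and $f=x^5+ax+b$. For $a\neq0$, the number $\sigma=-5b/(4a)$ satisfies
$$f(\sigma)=-\frac{b\,\Delta(a,b)}{1024a^5},\qquad f'(\sigma)=\frac{\Delta(a,b)}{256a^4}.$$
Consequently, if $p^2\mid\Delta(a,b)$ and $p\nmid10a$, then
\begin{equation}\label{eq:double}
f(\xi)\equiv0\pmod{p^2}\quad\mbox{and}\quad f'(\xi)\equiv0\pmod p\qquad\mbox{for all }\xi\in\sigma+p\Z_p.
\end{equation}

\subsection{Primes of medium size}

We use two mean value theorems for Dirichlet characters \cite[Chapters 6 and 10]{Mo}. For $q,T\geq1$,
\begin{align}
\sum_{\chi\bmod q}\int_{-T}^T\Big|\sum_{m\leq N}c_m\chi(m)m^{it}\Big|^2dt&\ll(qT+N)\sum_{m\leq N}|c_m|^2,\label{eq:second}\\
\sum_{\chi\bmod q}\int_{-T}^T|L(\tfrac12+it,\chi)|^4\,dt&\ll_\epsilon(qT)^{1+\epsilon}.\label{eq:fourth}
\end{align}

\begin{proposition}\label{prop:medium}
Let $X^{4.5}\leq P\leq X^6$. The number of pairs $(a,b)$ such that $a\neq0$, $f$ is irreducible, and $p^2\mid\Delta(a,b)$ for some prime $p\in[P,2P]$ is $O_\epsilon(P^{3/2}X^{1+\epsilon})$.
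\end{proposition}

\begin{proof}
Set
$$V=(P/X)^{1/2},\qquad U=XV,\qquad W=U^5/P^2,\qquad H=X^4U.$$
Since $p>2X^4$, we have $p\nmid10a$, and hence $p\nmid b$. By Dirichlet's approximation theorem, there are coprime integers $u,v$ with $u\equiv\sigma v\pmod p$, $1\leq v\leq V$ and $0<|u|\leq2U$. By \eqref{eq:double},
$$u^5+auv^4+bv^5=p^2w$$
for an integer $w\ll W$, and $w\neq0$ because $f$ is irreducible. With $q=v^4$, it follows that $p,u,w$ are prime to $q$ and
\begin{equation}\label{eq:cong}
p^2w\equiv u^5\pmod q,\qquad p^2w-u^5\ll qH.
\end{equation}
By \eqref{eq:double}, the triple $(p,u,v)$ determines $a$ modulo $p$, and hence $a$. It then determines $b$ modulo $p^2$, and hence $b$. It therefore suffices to show that for each $v\leq V$, there are $O(PX^{3/2+\epsilon})$ solutions $(p,u,w)$ of \eqref{eq:cong}.

Fix the signs of $u$ and $w$, and fix dyadic ranges $U_1\leq|u|<2U_1$ and $W_1\leq|w|<2W_1$. Put
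$$T=\max\{1,P^2W_1/(qH)\},\qquad Q=qT.$$
Then $\log|p^2w/u^5|$ lies in a fixed interval of length $O(1/T)$. For large $T$ this follows from \eqref{eq:cong}, and for bounded $T$ it follows from the dyadic ranges. Since $P^2W/H=V^4$ and $P^2/H\geq X^2$, we have
\begin{equation}\label{eq:Q}
X^2\leq Q\ll V^4,\qquad W_1\leq QH/P^2=QW/V^4.
\end{equation}

We detect the congruence with characters, and majorize the interval by a nonnegative function whose Fourier transform is supported in $[-T,T]$. The number of solutions is then
$$\ll\frac{X^\epsilon}Q\sum_{\chi\bmod q}\int_{-T}^T|S_1S_2S_3|\,dt,$$
where
$$S_1=\sum_{P\leq p\leq2P}\chi^2(p)p^{2it},\qquad S_2=\sum_{U_1\leq u<2U_1}\chi^5(u)u^{5it},\qquad S_3=\sum_{w\geq1}\psi(w/W_1)\chi(w)w^{it}.$$
Here $\psi\geq0$ is a fixed smooth function with compact support in $(0,\infty)$ that equals $1$ on $[1,2]$.

The maps $\chi\mapsto\chi^2$ and $\chi\mapsto\chi^5$ have fibres of size $O(X^\epsilon)$. Applying \eqref{eq:second} to $S_1$ and to $S_2^2$ gives
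$$\sum_\chi\int_{-T}^T|S_1|^2dt\ll X^\epsilon(Q+P)P,\qquad\sum_\chi\int_{-T}^T|S_2|^4dt\ll X^\epsilon(Q+U^2)U^2.$$
Write $S_3$ as a Mellin integral of $L(s-it,\chi)$, and move the contour to $\Re s=1/2$. This gives $S_3=S_3'+S_3''$, where the residue $S_3'$ vanishes unless $\chi$ is principal and is $O(W_1(1+|t|)^{-2})$. By \eqref{eq:fourth} and the rapid decay of the Mellin transform of $\psi$,
$$\sum_\chi\int_{-T}^T|S_3''|^4dt\ll X^\epsilon QW_1^2.$$

The contribution of $S_3'$ is $\ll X^\epsilon PUW_1/Q\leq X^\epsilon UH/P=X^{5+\epsilon}$, which is acceptable. By H\"older's inequality and \eqref{eq:Q}, the contribution of $S_3''$ is
$$\ll X^\epsilon(PUW_1)^{1/2}\Big(1+\frac PQ\Big)^{1/2}\Big(1+\frac{U^2}Q\Big)^{1/4}\leq X^\epsilon(PUW)^{1/2}\Big(\frac{(Q+P)^2(Q+U^2)}{QV^8}\Big)^{1/4}.$$
Recall that $U^2=PX$. If $Q\geq PX$, the last fraction is $\ll Q^2/V^8\ll1$. If $X^2\leq Q<PX$, then $(Q+P)^2/Q\ll P^2/X^2$, and the fraction is $\ll X^3/P\leq1$. Since $(PUW)^{1/2}=PX^{3/2}$, the proof is complete.
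\end{proof}

\subsection{Large primes}

\begin{proposition}\label{prop:fields}
Let $D\geq2$. The number of irreducible integer polynomials $x^5+c_2x^3+c_3x^2+c_4x+c_5$ with $|c_i|\leq X^i$ that define a field of absolute discriminant at most $D$ is $O_\epsilon(X^4D^{1/2+\epsilon})$.
\end{proposition}

We recall three facts from Bhargava's work on quadruples $A=(A_1,\ldots,A_4)$ of alternating $5\times5$ matrices. For $j<k$, let $(i;jk)$ denote the $(j,k)$-entry of $A_i$. Write $(i;jk)\preceq(i';j'k')$ if $i\leq i'$, $j\leq j'$ and $k\leq k'$.

\begin{itemize}
\item[(Q1)] To an integral $A$ is attached a quintic ring $R(A)$, together with a basis $\omega_1,\ldots,\omega_4$ of $R(A)/\Z$. Every maximal order arises in this way. The structure constants are forms of degree $5$ in $A$, the discriminant is a form of degree $40$, and the construction works over $\R$ as well. The group $\SL_5$ does not change the based ring, and $\SL_4$ acts on $(\omega_i)$ as it acts on $(A_i)$. See \cite{Bh1}.

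\item[(Q2)] Suppose that $R(A)$ is an order in a quintic field, and let $\gamma$ be one of
$$(1;25),\quad(1;34),\quad(2;15),\quad(2;24),\quad(3;14),\quad(3;23),\quad(4;13).$$
Then some entry $\preceq\gamma$ of $A$ is nonzero. See \cite[Lemma 10]{Bh2}.

\item[(Q3)] There is a compact set $E$ of real quadruples of nonzero discriminant with the following property. Let $\phi\geq0$ be a $\GL_4(\Z)\times\SL_5(\Z)$-invariant function on integral quadruples. Then the sum of $\phi$ over the orbits with $0<|{\rm Disc}|\leq D$ is
\begin{equation}\label{eq:average}
\ll\int\sum_{A\in\lambda(s,t)E}\phi(A)\ \prod_{i<i'}\frac{s_i}{s_{i'}}\prod_{j<j'}\frac{t_j}{t_{j'}}\ d^\times s\,d^\times t\,d^\times\lambda.
\end{equation}
Here $1\ll\lambda\ll D^{1/40}$, and $(s,t)$ runs over the positive diagonal elements of $\SL_4\times\SL_5$ with $s_1\ll\cdots\ll s_4$ and $t_1\ll\cdots\ll t_5$. This is the averaging formula of \cite[\S2]{Bh2}, with the unipotent and compact parts of the Siegel set absorbed into $E$.
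\end{itemize}

\noindent{\bf Proof of Proposition \ref{prop:fields}:}
If $R(A)$ is an order in a quintic field, let $\phi(A)$ be the number of nonzero elements of trace zero in $R(A)$ whose conjugates are all at most $2X$ in absolute value. Otherwise put $\phi(A)=0$. A root of one of our polynomials is such an element of a maximal order, so it suffices to bound \eqref{eq:average}.

Let $A\in\lambda(s,t)E$ with $\phi(A)\neq0$. By (Q1), the action of $\lambda(s,t)$ multiplies $\omega_i$ by $\lambda^5s_i$. As $E$ is compact, the shortest nonzero vector of $R(A)/\Z$ in the Minkowski metric has length $\asymp\lambda^5s_1$. Hence
\begin{equation}\label{eq:phi}
\phi(A)\ll(X/\lambda^5s_1)^4.
\end{equation}
An irrational algebraic integer has two conjugates at distance at least $1$, so we also have $\lambda^5s_1\gg1$.

The entry $(i;jk)$ of $A$ is $O(\wt(i;jk))$, where $\wt(i;jk)=\lambda s_it_jt_k$. Up to constants, the weights increase with $\preceq$. By (Q2), the seven entries listed there have weight $\gg1$, and so do all entries above them. Thirteen entries $\gamma$ remain. We pair each with one of the seven, called $\gamma'$:
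$$\begin{array}{ccc|ccc}
\gamma&\gamma'&\wt(\gamma')/\wt(\gamma)&\gamma&\gamma'&\wt(\gamma')/\wt(\gamma)\\\hline
(1;12)&(1;25)&t_5/t_1&(2;13)&(4;13)&s_4/s_2\\
(1;13)&(1;34)&t_4/t_1&(2;14)&(3;14)&s_3/s_2\\
(1;14)&(1;34)&t_3/t_1&(2;23)&(2;24)&t_4/t_3\\
(1;15)&(1;25)&t_2/t_1&(3;12)&(3;14)&t_4/t_2\\
(1;23)&(1;25)&t_5/t_3&(3;13)&(4;13)&s_4/s_3\\
(1;24)&(1;25)&t_5/t_4&(4;12)&(4;13)&t_3/t_2\\
(2;12)&(2;15)&t_5/t_2&&&
\end{array}$$
Each such $\gamma$ has $O(1+\wt(\gamma))=O(\wt(\gamma'))$ possible values. For every other entry, the number of possible values is at most a constant times its weight. The product of all forty weights is $\lambda^{40}$. The table contains each ratio $t_{j'}/t_j$ with $j<j'$ exactly once, and each ratio $s_{i'}/s_i$ with $2\leq i<i'$ exactly once. By \eqref{eq:phi} and $s_1s_2s_3s_4=1$, the integrand in \eqref{eq:average} is therefore
$$\ll\lambda^{40}\cdot\frac{s_1^3}{s_2s_3s_4}\cdot\Big(\frac X{\lambda^5s_1}\Big)^4=\lambda^{20}X^4\ll D^{1/2}X^4.$$

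It remains to bound the measure of its support. There $s_1\gg\lambda^{-5}$, so $\log s_i=O(\log D)$ for all $i$. Since $\wt(4;13)\gg1$, we have $t_2t_4\gg t_1t_3\gg D^{-O(1)}$. Hence $t_5\ll D^{O(1)}$, and so $\log t_j=O(\log D)$ for all $j$. The support thus has measure $O(\log^8D)$. \hfill$\Box$

\subsection{Proof of Theorem \ref{thm:tail}(b)}

There are $O(X^5)$ pairs with $a=0$. There are also $O(X^5)$ pairs with $f$ reducible. Indeed, all roots of $f$ are $O(X)$. An integer root together with $a$ determines $b$, and each of the $O(X^3)$ possible quadratic factors determines $(a,b)$. We discard these pairs.

Suppose that $X<p\leq X^{4.5}$ and $p^2\mid\Delta(a,b)$. If $p\mid a$ then $p\mid b$. Otherwise $a$ confines $b$ to at most four classes modulo $p^2$. So each such prime accounts for $O(X^9/p^2+X^4)$ pairs, and the total is $O(X^{8.5})$.

By Proposition \ref{prop:medium}, the primes $X^{4.5}<p\leq X^{5.2}$ account for $O(X^{8.8+\epsilon})$ pairs.

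Finally, suppose that $p>X^{5.2}$. By \eqref{eq:double}, we have $f\in(p,x-\xi)^2$ for some integer $\xi$, so the order $\Z[x]/(f)$ is not maximal at $p$. The field defined by $f$ therefore has absolute discriminant at most $|\Delta(a,b)|/p^2\ll X^{9.6}$. By Proposition \ref{prop:fields}, there are $O(X^{8.8+\epsilon})$ such pairs. \hfill$\Box$

\section{Proof of Theorems \ref{thm:many}, \ref{thm:two} and \ref{thm:trinomial}}\label{sec:proof}

Let $F$ have no repeated factor, and let $\B\subset\Z^n$ be a box centred at the origin with sides between $B$ and $B^{O(1)}$. Let $N^\sharp$ be the number of $\bx\in\B$ such that $p^2\mid F(\bx)$ for some prime $p>B^{1/2}$. We claim that
\begin{equation}\label{eq:sieve}
\#\{\bx\in\B\colon F(\bx)\mbox{ is squarefree}\}=\kS(F)|\B|+O\big(B^\epsilon(|\B|B^{-1/4}+N^\sharp)\big).
\end{equation}

The locus $F=\nabla F=0$ has codimension at least $2$, so $\rho_F(m^2)\ll m^{2n-2+\epsilon}$ for squarefree $m$. For $m\leq B^{1/2}$, the number of $\bx\in\B$ with $m^2\mid F(\bx)$ is
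$$N_m=|\B|\,\rho_F(m^2)m^{-2n}\big(1+O(m^2/B)\big).$$
With $M=B^{1/4}$, this gives $\sum_{m\leq M}\mu(m)N_m=\kS(F)|\B|+O(|\B|M^{-1+\epsilon})$.

This sum gives $\bx$ the correct weight unless $m^2\mid F(\bx)$ for some squarefree $m>M$. Such an $m$ has either a prime factor above $B^{1/2}$ or a divisor in $(M,M^2]$. So there are $O(N^\sharp+|\B|M^{-1+\epsilon})$ such points. Each has weight $O(B^\epsilon)$, except for the $O(|\B|/B)$ zeros of $F$, which have weight $O(M)$. This proves \eqref{eq:sieve}.

Theorem \ref{thm:many} follows from \eqref{eq:sieve} and Theorem \ref{thm:tail}(a).

For Theorem \ref{thm:two}, we rescale as in \cite{SW}. Put $e_1=(256\beta)^3\cdot3125\alpha$ and $e_2=256\beta e_1$. Then $\Delta(e_1a,e_2b)$ is a fixed nonzero integer multiple of $\alpha a^5+\beta b^4$. Take $B=X^4$ in \eqref{eq:sieve}. Theorem \ref{thm:tail}(b), applied with a constant multiple of $X$, gives $N^\sharp\ll X^{8.8+\epsilon}$, and Theorem \ref{thm:two} follows.

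Finally, $4\mid\Delta(a,b)$ exactly when $b$ is even, and $25\mid\Delta(a,b)$ exactly when $5\mid a$. The local factors at $2$ and $5$ are thus $1/2$ and $4/5$. For any other prime $p$, the curve $\Delta=0$ has $p-1$ smooth points over $\mathbb F_p$, and each lifts to $p$ zeros modulo $p^2$. All $p^2$ lifts of the origin are zeros as well. Hence $\rho_\Delta(p^2)=2p^2-p$, and Theorem \ref{thm:trinomial} follows from Theorem \ref{thm:two}. \hfill$\Box$

\end{document}
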